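\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\T}{\mathcal T}
\newcommand{\bd}{\boldsymbol\delta}

\begin{document}
\title{Sparse Equidistribution of Arbitrary Unipotent Orbits\\ in Finite-Volume Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
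\maketitle

\begin{abstract}
Let $\Gamma$ be any lattice in a semisimple linear Lie group $G$ without compact factors, or an arithmetic lattice in any real algebraic group $G$. We prove that for all small $\gamma>0$, every unipotent one-parameter subgroup $\{u(t)\}$ and every point $p\in\Gamma\backslash G$, the sequence $\{pu(n^{1+\gamma})\}$ is equidistributed in the closure of the orbit of $p$. This extends theorems of Venkatesh, Zheng and Streck from horocycle flows to arbitrary unipotent flows. No Diophantine condition is imposed on $p$, and no spectral gap is used. The main step is a power saving, uniform in $p$, for orbit integrals twisted by the phases $e^{2\pi ikt^\vartheta}$.
\end{abstract}

\section{Introduction}
Let $\Gamma$ be a lattice in a Lie group $G$, and let $\{u(t)\}$ be a unipotent one-parameter subgroup. Ratner \cite{R1,R2} proved that the closure of any orbit $\{pu(t)\}$ in $\Gamma\backslash G$ carries a homogeneous probability measure $\mu_p$, and that
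\begin{equation}\label{ratner}
\frac1T\int_0^Tf(pu(t))\,dt\to\int f\,d\mu_p
\end{equation}
for all bounded continuous $f$. Shah \cite{Sh} asked whether such a statement survives when $t$ is restricted to a sparse set such as the squares. The expectation that it holds along $\{n^{1+\gamma}\}$, for every initial point, is known as Shah's conjecture.

For the horocycle flow on $\Gamma\backslash\PSL(2,\mathbb R)$ the conjecture is known when $\gamma$ is small. Venkatesh \cite{V} treated cocompact lattices, and the range of $\gamma$ was improved by Tanis and Vishe \cite{TV} and by Flaminio, Forni and Tanis \cite{FFT}. Zheng \cite{Z} treated non-uniform lattices under a Diophantine condition on $p$, which Streck \cite{St} later removed. Other sparse problems for horocycles and horospheres are studied in \cite{SU,Mc,Ka,FKR,KR,An}.

All these works concern horospherical subgroups, whose orbits equidistribute with a rate because of mixing. Venkatesh's method needs such a rate. For other unipotent flows, polynomial rates have been obtained on some special arithmetic quotients, for orbits that keep away from intermediate closed orbits; see the work of Lindenstrauss, Mohammadi, Wang and Yang \cite{LMW,LMWY,LMY}. To reach every initial point one must also handle orbits which stay near closed orbits of non-semisimple subgroups for very long times. These orbits really do resonate with arithmetic progressions.

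In this paper we prove the conjecture for small $\gamma$, for all unipotent flows and all points. We allow $(G,\Gamma)$ to be of one of the following kinds, or a product of one pair of each kind.
\begin{enumerate}
\item[(a)] $G$ is a connected semisimple linear Lie group without compact factors, and $\Gamma$ is any lattice.
\item[(b)] $G=\mb G(\mathbb R)$ for a linear algebraic $\mathbb Q$-group $\mb G$, and $\Gamma$ is a lattice commensurable with $\mb G(\mathbb Z)$.
\end{enumerate}

\begin{theorem}[Main theorem]\label{main}
There is $\gamma_0=\gamma_0(G,\Gamma)>0$ such that for every unipotent one-parameter subgroup $\{u(t)\}$ of $G$, every $p\in\Gamma\backslash G$, every $0<\gamma<\gamma_0$ and every bounded continuous function $f$,
$$\frac1N\sum_{n=0}^{N-1}f(pu(n^{1+\gamma}))\to\int_{\Gamma\backslash G}f\,d\mu_p.$$
\end{theorem}

\begin{remark}\label{rate}
For compactly supported Lipschitz $f$ we will show that the left side equals $\frac1N\int_0^Nf(pu(x^{1+\gamma}))\,dx+O(N^{-\delta'})$, uniformly in $p$, for some $\delta'=\delta'(G,\Gamma)>0$. The constants $\gamma_0$ and $\delta'$ come from a compactness argument and are not explicit.
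\end{remark}

Applying the theorem to $\Gamma\backslash G\times\mathbb R/\mathbb Z$ gives a statement about a set of integers of density zero.

\begin{corollary}\label{cor}
There is $\gamma_1=\gamma_1(G,\Gamma)>0$ such that for $0<\gamma<\gamma_1$ and all $u$ and $p$, the sequence $\{pu(\lfloor n^{1+\gamma}\rfloor)\}$ has the same limiting distribution as $\{pu(n)\}$.
\end{corollary}

The main theorem follows from \eqref{ratner} and the next estimate. We write $e(x)=e^{2\pi ix}$.

\begin{theorem}\label{osc}
There is $\delta=\delta(G,\Gamma)>0$ with the following property. Let $\{u(t)\}$ be unipotent, let $f$ be a compactly supported Lipschitz function on $\Gamma\backslash G$, and let $0<\vartheta<1$. If $T\geq T_0(u,f,\vartheta)$, then
$$\left|\int_Jf(pu(t))\,e(\xi T^{1-\vartheta}t^\vartheta)\,dt\right|\leq T^{1-\delta}$$
for all $p\in\Gamma\backslash G$, all intervals $J\subset[T,2T]$ and all real $\xi$ with $T^{-\delta}\leq|\xi|\leq T^\delta$.
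\end{theorem}

Closed horocycles show that this fails for $\vartheta=1$. The proof has two halves. We first show that if a piece of an orbit correlates with $e(\lambda t)$, then $\lambda$ belongs to an explicit set, which we call the algebraic spectrum. Along an orbit the elements of this set move like rational functions of $t$. The second half is that they therefore cannot follow the frequency $t^{\vartheta-1}$ of our phase. We never identify where a finite piece of an orbit equidistributes. This is replaced by an entropy inequality (Proposition \ref{entropy}), valid for arbitrary lattices, which says that an orbit contains many pairs of pieces that shadow each other only after a quadratic change of time.

Section 2 collects the tools. In section 3 we define the algebraic spectrum and study how it moves. Section 4 contains the entropy inequality. In section 5 we show that resonant frequencies lie in the algebraic spectrum. The theorems above are proved in section 6, and section 7 contains some comments.

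Several ideas are borrowed. The polynomial drift of section 5 is Ratner's \cite{R1}, and its combination with entropy is in the spirit of Margulis and Tomanov \cite{MT}. The two families of boxes in section 4 are the Bowen and Kakutani--Bowen balls of Kanigowski, Vinhage and Wei \cite{KVW}, who studied them for the Haar measure. The use of submodularity to show that expansion does not decrease dimension is close to the multislicing of B\'enard and He \cite{BH}. Section 3 is a form of linearization \cite{DM,LMMS}, and for $\PSL(2,\mathbb R)$ the comparison of $t^\gamma$ with the slowly varying period of a nearby closed horocycle is made in \cite{St}. Measuring sets by exponents in an ultraproduct follows Hrushovski \cite{H}.

\section{Prerequisites}
Lie algebras carry Euclidean norms and groups carry left-invariant metrics. If $P$ is a vector-valued polynomial of degree at most $D$ on a Euclidean ball $J$, then the Remez inequality says that
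$$|\{x\in J:|P(x)|<\epsilon\sup\nolimits_J|P|\}|\ll\epsilon^{1/D}|J|.$$
On an interval, Markov's inequality gives $\sup_J|P'|\ll\sup_J|P|/|J|$. We also need three known theorems.

\begin{theorem}[Kleinbock and Margulis \cite{KM}]\label{KM}
Let $g:J\to\SL(n,\mathbb R)$ be a polynomial map of degree at most $D$ on an interval. Suppose that for every nonzero primitive subgroup $\Delta\subset\mathbb Z^n$, the covolume of $\Delta g(t)$ is at least $1$ for some $t\in J$. Then the set of $t$ for which $\mathbb Z^ng(t)$ has a nonzero vector shorter than $\epsilon$ has measure at most $C\epsilon^\alpha|J|$, where $C,\alpha>0$ depend only on $n,D$.
\end{theorem}

\begin{theorem}[Green and Tao {\cite[Theorem 2.9]{GT}}]\label{GT}
Consider a nilmanifold of dimension $d$ with a $Q$-rational Mal'cev basis, $Q\geq2$, and a vector $c$ in its Lie algebra with $|c|\leq Q$. Suppose that the average of a function of Lipschitz norm $1$ over $\{x\exp(tc):|t|\leq\ell\}$ differs from its integral by more than $1/Q$. Then there is a nontrivial horizontal character $\eta$ with $|\eta|\leq Q^{C}$ and $|\eta(c)|\leq Q^{C}/\ell$, where $C=C(d)$.
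\end{theorem}

The theorem is stated in \cite{GT} for sequences, and this form follows by sampling with a step $Q^{-O(1)}$. Suitable Mal'cev bases exist as soon as the structure constants and the lattice are described by rational numbers of height $Q^{O(1)}$ \cite[Proposition A.9]{GT}.

\begin{theorem}[Garland and Raghunathan \cite{GR}]\label{GR}
Let $\Gamma$ be a non-uniform lattice in a simple linear Lie group $G$ of real rank one. The maximal unipotent subgroups $N$ in which $\Gamma\cap N$ is a lattice form finitely many $\Gamma$-conjugacy classes. Let $\omega_N\in\bigwedge^{\dim N}\mf n$ represent the covolume of $\Gamma\cap N$. There are $\epsilon_0,C>0$ such that for each $g\in G$ at most one $N$ has $|g^{-1}\omega_N|<\epsilon_0$, and the injectivity radius at $\Gamma g$ is $\gg\min(1,\min_N|g^{-1}\omega_N|)^C$.
\end{theorem}

We will prove Theorem \ref{osc} by contradiction, passing to an ultraproduct of counterexamples. Fix a nonprincipal ultrafilter on $\mathbb N$. An \emph{internal} object is a sequence of ordinary objects modulo the ultrafilter, and a \emph{standard} object is a constant sequence. Until the end of the proof of Theorem \ref{osc}, numbers, sets and functions are internal unless we say otherwise. We use countable saturation: countably many internal conditions can be met simultaneously if any finitely many can. In particular, an internal set of integers contains arbitrarily large standard integers only if it contains an infinite one, and it contains all infinite positive integers only if it contains a standard one.

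Fix an infinite number $R$. We write $x\ll y$ or $x=O(y)$ when the implied constant is standard. We write $x\lesssim y$ if $x\leq R^\epsilon y$ for every standard $\epsilon>0$. A number $x$ is \emph{moderate} if $|x|\leq R^B$ for some standard $B$, and \emph{huge} otherwise. It is \emph{tiny} if $|x|\leq R^{-B}$ for all standard $B$, and $x\approx y$ means that $x-y$ is tiny. A group element is moderate if it and its inverse have moderate entries. A point of a homogeneous space is moderate if it has a moderate representative.

The moderate numbers form a (non-internal) valuation ring $\mc O$, whose maximal ideal $\mf o$ consists of the tiny numbers. The residue field $\mathbb K=\mc O/\mf o$ is real closed and contains the standard reals. The quotients of moderate integers form a subfield $\mathbb Q_R$ of $\mc O$. Since $\mc O$ is henselian, a maximal subfield $\mathbb K_0\subset\mc O$ containing $\mathbb Q_R$ maps isomorphically onto $\mathbb K$.

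In a group, $O(\epsilon)$ denotes an element at distance $\ll\epsilon$ from the identity. We will use the fact that
\begin{equation}\label{path}
s\mapsto\exp(s(X+E))\exp(-sX)\quad\text{has left-invariant velocity}\quad\Ad(\exp sX)E.
\end{equation}
Thus $\exp(X+E)=\exp(X)\,O((2+|X|)^{O(1)}|E|)$ when $X$ is nilpotent.

\begin{definition}
A subset $\T$ of an interval $J$ is \emph{large} if $|\T|\gtrsim|J|$, and \emph{thin} otherwise. A point $t\in\T$ is a \emph{density point} if $|\T\cap[t,t+\ell]|\gtrsim\ell$ for all $0<\ell\leq|J|$.
\end{definition}

\begin{lemma}\label{large}
Let $\T\subset J$ be large.
\begin{enumerate}
\item Given countably many internal sets, $\T$ has a large subset which is contained in or disjoint from each of them.
\item $\T$ contains a large set of density points of $\T$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $k$ sets we can achieve (1) with a subset of measure at least $2^{-k}|\T|\geq R^{-1/k}|J|$. Now use saturation. For (2), let $\kappa=|\T|/|J|$. By the covering lemma on the line, the points of $\T$ which start an interval of length at most $|J|$ where $\T$ has density less than $\kappa/100$ have measure at most $|\T|/2$.
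\end{proof}

So by passing to a large subset we can avoid countably many thin sets, and make the standard parts of countably many functions constant. We can also arrange that a property described by countably many internal conditions holds everywhere or nowhere. We call this \emph{regularizing}.

\section{The Algebraic Spectrum}
In sections 3 and 5 we work in the following setting. Let $G_0$ be a standard semisimple linear Lie group with a lattice $\Gamma_0$. Let $G_1$ be a standard linear Lie group, and let $A\subset G_1$ be a closed subgroup identified with the real points of a $\mathbb Q$-group $\mb A\subset\SL_n$. Let $\Gamma_1$ have finite index in $\mb A(\mathbb Z)$. Put
$$X=X_0\times\Gamma_1\backslash G_1,\qquad X_0=\Gamma_0\backslash G_0.$$
(The case $A\neq G_1$ is only needed for the cusps of rank one lattices.) Let $u(t)=\exp(tu)$, where $u=(u_0,u_1)$ is nilpotent, $u_0$ is standard and $u_1$ is moderate.

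A point $z=(x,\Gamma_1g)$ is \emph{regular} if $x$ and $g$ can be taken moderate and $\Ad(g)u_1$ reduces mod $\mf o$ to a nilpotent matrix in $\mf a(\mathbb K)$. A subspace $\mf v\subset\mf g_1$ is \emph{rational at} $z$ if $\Ad(g)\mf v$ is a subspace of $\mf a$ defined over $\mathbb Q_R$. Rational linear forms are defined similarly. Since $\mathbb Q_R$ embeds in $\mathbb K$, rational objects are determined by their reductions mod $\mf o$, and reduction commutes with taking their sums, intersections and stabilizers.

Equivalently, $\mf v$ is rational at $z$ if $\mf v\cap\Ad(g^{-1})\mf a(\mathbb Z)$ is a lattice in $\mf v$ and the wedge product $\omega$ of a basis of this lattice is moderate. We call $\omega$ the \emph{Pl\"ucker vector}. It is never tiny. The transported subspace $\Ad(h^{-1})\mf v$ has Pl\"ucker vector $h^{-1}\omega$ at $zh$.

\begin{lemma}\label{algebra}
Let $\mf h$ be a finite-dimensional Lie algebra over a field of characteristic zero, and let $u\in\mf h$. Call an ideal $\mf m$ admissible if $u\in\ad(u)^2\mf h+\mf m$.
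\begin{enumerate}
\item The intersection of two admissible ideals is admissible.
\item If $\mf m$ is admissible, then $\mf m\cap[u,\mf h]\subset[\mf h,\mf m]$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $u=[u,[u,v]]$ in $\mf h/\mf m$, then $h=-2[u,v]$ satisfies $[h,u]=2u$ and lies in the image of $\ad u$. By Morozov's lemma \cite[VIII, \S11]{Bou} there is a homomorphism $\mf{sl}_2\to\mf h/\mf m$ taking the raising element to $u$. So in any $\mf h/\mf m$-module, submodules have $u$-invariant complements. Applying this to the trivial submodule $\mf m/[\mf h,\mf m]$ of $\mf h/[\mf h,\mf m]$ gives (2).

For (1), let $u=\ad(u)^2v'+m'$ with $m'$ in a second admissible ideal $\mf m'$. Modulo $\mf m$, the vector $m'$ lies both in the image of $\ad(u)^2$ and in the submodule $(\mf m'+\mf m)/\mf m$. Hence $m'=\ad(u)^2w+m$ with $w\in\mf m'$ and $m\in\mf m$. Then $m\in\mf m\cap\mf m'$ and $u=\ad(u)^2(v'+w)+m$.
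\end{proof}

\begin{definition}
Let $z$ be regular. Let $\mf h(z)$ be the smallest subalgebra which is rational at $z$ and contains $u_1$ mod $\mf o$. The \emph{algebraic spectrum} $\Sigma(z)\subset\mathbb K$ is the set of all values $\chi(\zeta)$, where $\mf m$ is a rational ideal of $\mf h=\mf h(z)$, $\chi$ is a rational linear form on $\mf m$ vanishing on $[\mf h,\mf m]$, and $\zeta\in\mf m$ satisfies $u_1-\zeta\in\ad(u_1)^2\mf h$. The last condition is read over $\mathbb K$.
\end{definition}

Note that $\dim\mf h(z)$ and $\Sigma(z)$ depend only on the reduction of $\Ad(g)u_1$, and that $\Sigma(z)=-\Sigma(z)$.

\begin{proposition}\label{linear}
Let $T$ be huge, $z\in X$ and $z_t=zu(t)$. Let $\lambda(t)=\xi(t/T)^{\vartheta-1}$, where $\xi$ is moderate, $0<\vartheta<1$, and none of $\xi,\vartheta,1-\vartheta$ is tiny. Then there is no large set $\T\subset[T,2T]$ such that $z_t$ is regular and $\lambda(t)\in\Sigma(z_t)$ for all $t\in\T$.
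\end{proposition}
\begin{proof}
Suppose there is one. By a \emph{datum} at $t$ we mean a triple $(\mf h,\mf m,\chi)$, rational at $z_t$, consisting of a subalgebra, an ideal, and a form on $\mf m$ vanishing on $[\mf h,\mf m]$, such that over $\mathbb K$
\begin{equation}\label{datum}
(u_1,\lambda)\in(\ad(u_1)^2\mf h\times\{0\})+\operatorname{graph}(\chi)
\end{equation}
with $\lambda=\lambda(t)$. By Lemma \ref{algebra}(2), a given triple satisfies \eqref{datum} for at most one $\lambda\in\mathbb K$.

For $t\in\T$ exactly one datum minimizes $(\dim\mf h,\dim\mf m)$ lexicographically. Indeed, we must have $\mf h=\mf h(z_t)$. By Lemma \ref{algebra} we may restrict $\chi$ to the smallest rational admissible ideal, so $\mf m$ is this ideal. If two forms on $\mf m$ gave the same $\lambda$, the kernel of their difference would be a smaller rational admissible ideal.

After regularizing, the two minimal dimensions are constant on $\T$. Also, the Pl\"ucker vectors of $\mf h$ and $\operatorname{graph}(\chi)$, and vectors witnessing \eqref{datum}, have norm at most $R^{B_0}$ for a fixed standard $B_0$. The minimal datum then depends internally on $t$, because among the triples of these dimensions and this size it is the one with the least error in \eqref{datum}.

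Fix a density point $t$. Let $\omega$ be the pair of Pl\"ucker vectors of its datum, and put $\omega(\tau)=u(-\tau)\omega$. Let $\ell_1\leq T$ be maximal such that $|\omega(\tau)-\omega|\leq1$ on $[0,\ell_1]$. If $\tau/\ell_1$ is tiny, then $\omega(\tau)\approx\omega$ and $\lambda(t+\tau)\approx\lambda(t)$. So if moreover $t+\tau\in\T$, the transported triple is the minimal datum at $t+\tau$. By saturation this conclusion holds for all $0\leq\tau\leq\ell$ with $t+\tau\in\T$, where $\ell=\ell_1R^{-B}$ and $B$ is standard. The corresponding numbers $\theta=\tau/\ell$ form a large subset $\Theta$ of $[0,1]$, which has infinite image in $\mathbb K$.

The polynomial $\theta\mapsto\omega(\ell\theta)$ has moderate coefficients, and we reduce it mod $\mf o$. Consider the pairs $(\theta,\lambda)\in\mathbb K^2$ for which the reduced vectors represent a triple satisfying \eqref{datum}. This set is defined by rank conditions, has at most one point over each $\theta$, and is infinite. By linear algebra over $\mathbb K(\theta)$ it agrees, apart from finitely many $\theta$, with the graph of a rational function $\Lambda$.

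\smallskip
\noindent Case 1: $\ell/T$ is tiny. Then $\lambda(t+\ell\theta)\approx\lambda(t)$ for moderate $\theta$, so $\Lambda$ is this constant. Hence for every moderate $\theta$ with $t+\ell\theta\in\T$, outside finitely many classes mod $\mf o$, the transported triple is the minimal datum, and $|\omega(\ell\theta)|\leq2R^{B_0}$. For each standard $B'$ this holds on a large subset of $[0,R^{B'}]$. By the Remez inequality, the nonconstant coefficients of $\omega(\ell\theta)$ are tiny. This contradicts the maximality of $\ell_1<T$.

\smallskip
\noindent Case 2: $\ell/T$ is not tiny. Put $x=(t+\ell\theta)/T$. We obtain polynomials $P_1,P_2$ of standard degree with moderate coefficients, $P_2\not\approx0$, such that $x^{\vartheta-1}P_2(x)-P_1(x)$ is tiny at infinitely many points of $[1,2]$ which are distinct mod $\mf o$. Let $k>\deg P_1$. By the mean value theorem for divided differences, the same is true of the $k$-th derivative. This derivative is $x^{\vartheta-1-k}P_3(x)$, where the $j$-th coefficient of $P_3$ is that of $P_2$ times $\prod_{i=1}^k(\vartheta+j-i)$. So $P_3$ reduces to a nonzero polynomial with infinitely many roots, which is impossible.
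\end{proof}

\section{Entropy of Bowen Boxes}
Let $\T$ be a large subset of an interval $J$ of huge length. We consider partitions $\mc P$ of $\T$ into moderately many atoms, and write $\mc P(t)$ for the atom of $t$. Given countably many partitions, we regularize so that on a large set $\T_1\subset\T$ we have
$$|\mc P(t)|=R^{-H(\mc P)+o(1)}|J|$$
for each of them and for their finite joins. Here $H(\mc P)\geq0$ is a standard number and $o(1)$ is infinitesimal. If further partitions are needed during an argument, we shrink $\T_1$ for the duration of that argument. This does not change the values already defined.

\begin{lemma}\label{part}
\begin{enumerate}
\item If inside some large subset of $\T_1$ each atom of $\mc P$ meets $\lesssim R^a$ atoms of $\mc Q$, then $H(\mc Q)\leq H(\mc P\vee\mc Q)\leq H(\mc P)+a$.
\item $H(\mc P\vee\mc Q\vee\mc Q')+H(\mc P)\leq H(\mc P\vee\mc Q)+H(\mc P\vee\mc Q')$.
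\end{enumerate}
\end{lemma}
\begin{proof}
Let $\epsilon>0$ be standard. In (1), the atoms $P\cap Q$ which meet the subset and have measure less than $R^{-a-\epsilon}|P|$ cover a thin set. In (2), the numbers $|P\cap Q||P\cap Q'|/|P|$ add up to $|\T|$. So the atoms $P\cap Q\cap Q'$ whose measure is less than $R^{-\epsilon}$ times this number cover a thin set.
\end{proof}

Let $y_t=yu(t)$ be an orbit in the quotient of a Lie group by a discrete subgroup. A \emph{box} is a symmetric convex body $\mf b$ of moderate size in the Lie algebra such that, for some standard $\epsilon>0$, we have $[\mf b,\mf b]\subset R^{-\epsilon}\mf b$ and $v\mapsto y_t\exp v$ is injective on $R^\epsilon\mf b$ for all $t\in\T$. By the Campbell--Hausdorff formula, on $K\mf b$ with $K\lesssim1$ the group law differs from addition by an infinitesimal multiple of $\mf b$, and Haar measure is comparable to Lebesgue measure.

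Choose a maximal set of centres $t_\alpha\in\T$ with the sets $y_{t_\alpha}\exp\mf b$ disjoint, and assign each $t\in\T$ to a centre with $y_t\in y_{t_\alpha}\exp(3\mf b)$. This gives a partition $\mc P_{\mf b}$, and we put $H(\mf b)=H(\mc P_{\mf b})$. Two times in one atom satisfy $y_{t'}\in y_t\exp(7\mf b)$. If $\mf b\subset K\mf b'$ are boxes and $1\leq K\lesssim1$, then comparing volumes shows that
\begin{equation}\label{count}
\{t':y_{t'}\in y_t\exp(K\mf b')\}\text{ meets }\lesssim\vol\mf b'/\vol\mf b\text{ atoms of }\mc P_{\mf b}.
\end{equation}
In particular, boxes which agree up to factors $\lesssim1$ have the same entropy. We call them equivalent.

\begin{lemma}\label{boxes}
\begin{enumerate}
\item If $\mf b\subset\mf b'$ and $\vol\mf b'\lesssim R^a\vol\mf b$, then $0\leq H(\mf b)-H(\mf b')\leq a$.
\item If $\mf b_1,\mf b_2\subset\mf b_3$, then $H(\mf b_1\cap\mf b_2)+H(\mf b_3)\leq H(\mf b_1)+H(\mf b_2)$.
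\item For standard $s\geq0$ and $d$ there are $0=\tau_0,\tau_1,\dots,\tau_d\in[0,R^s]$, at mutual distances $\gtrsim R^s$, such that after shrinking $\T_1$ we have $H(\Ad(u(\tau_i))\mf b)=H(\mf b)$ whenever $H(\mf b)$ was already defined and $\Ad(u(\tau_i))\mf b$ is a box.
\item If $\mf b\subset\mf b'$ and the segment $\mf b'\cap\mathbb Ru$ is $R^a$ times as long as $\mf b\cap\mathbb Ru$, then $H(\mf b)-H(\mf b')\geq a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (2) follow from \eqref{count} and Lemma \ref{part}. In (2), injectivity on $7\mf b_3$ shows that the displacement between two points of one atom of $\mc P_{\mf b_1}\vee\mc P_{\mf b_2}$ lies in $7(\mf b_1\cap\mf b_2)$.

For (3), Lemma \ref{large}(2) and Fubini's theorem give separated $\tau_i$ for which the set of $t$ with all $t+\tau_i\in\T_1$ is large. On this set, each atom of the translated partition $\mc P_{\mf b}-\tau_i$ meets $\lesssim1$ atoms of the partition attached to $\Ad(u(\tau_i))\mf b$, and conversely. The proof of Lemma \ref{part}(1) applies.

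For (4), let $P\in\mc P_{\mf b}$ meet $P'\in\mc P_{\mf b'}$, and let $t_\alpha$ be the centre of $P'$. Put $\widetilde P'=\{t\in3J:y_t\in y_{t_\alpha}\exp(20\mf b')\}$. By injectivity, $\widetilde P'$ contains $\gg R^a$ disjoint translates of $P$. The sets $\widetilde P'$ have bounded overlap. So for each standard $\epsilon>0$ we have $R^a|P|\ll|\widetilde P'|\leq R^\epsilon|P'|$ outside a thin set.
\end{proof}

Now let the space be a standard finite-volume quotient $Y$ of a semisimple linear Lie group $L$, and let $u\neq0$ be standard and nilpotent. Choose $V_0\cong\mf{sl}_2$ containing $u$, and decompose $\mf l=V_0\oplus\dots\oplus V_k$ into irreducible $V_0$-modules. Let $e_{ij}$ $(0\leq j\leq d_i)$ be a weight basis of $V_i$ with $[u,e_{ij}]=e_{i,j-1}$, $[u,e_{i0}]=0$ and $e_{00}=u$. Parametrize the diagonal subgroup so that
$$\Ad(a(s))e_{ij}=R^{sw_{ij}}e_{ij},\qquad w_{ij}=d_i/2-j.$$
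We assume that for some standard $C_0$,
\begin{equation}\label{rec}
\text{the injectivity radius at }y_ta(s)\text{ is at least }R^{-C_0}\text{ for all }t\in\T\text{ and standard }s\in\mathbb N\cup\{0\}.
\end{equation}
For a standard vector $\mb x=(x_{ij})$ put
$$\mf b(s,\mb x)=\Ad(a(s))\Big\{\sum v_{ij}e_{ij}:|v_{ij}|\leq R^{-x_{ij}}\Big\}=\mf b(0,\mb x-s\mb w),\qquad h(s,\mb x)=H(\mf b(s,\mb x)).$$
Let $\bd_{ij}$ be the coordinate vectors, and let
$$\mb 1_i=\sum_j\bd_{ij},\qquad\mb 1=\sum_i\mb 1_i,\qquad\mb m=\sum_i\frac{d_i}2\mb 1_i,\qquad\mb m'=\mb m-\mb 1_0.$$

Let $\rho$ be large and standard. If $s\geq-1$, $\alpha,\beta\geq0$ and the entries of $\mb y$ lie in $[0.9\rho,1.6\rho]$, then $\mf b(s,\alpha\mb m+\beta\mb m'+\mb y)$ is a box. This follows from \eqref{rec}, from $[V_0,V_i]\subset V_i$, and from the fact that $[V_i,V_j]$ has a component in $V_l$ only if $d_l\leq d_i+d_j$. Since $Y$ has finite volume,
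\begin{equation}\label{bounded}
0\leq h(s,\mb x)\leq\sum x_{ij}\quad\text{uniformly in }s.
\end{equation}
We define $h$ first for rational parameters. By Lemma \ref{boxes}(1) it is Lipschitz with a constant depending only on $L$, so it extends to real parameters, together with all inequalities below. Put
$$b(S)=h(S,S\mb m+\rho\mb 1),\qquad b'(S)=h(S,S\mb m'+\rho\mb 1).$$
The first box consists of the displacements which stay small for time $R^S$. The second consists of those which do so after a change of time. Changing $\rho$ alters $b$ and $b'$ by bounded amounts.

\begin{proposition}\label{entropy}
We have $\displaystyle\limsup_{S\to\infty}\frac{b'(S)}S\leq\liminf_{S\to\infty}\frac{b(S)}S-3$.
\end{proposition}
\begin{proof}
Throughout, $\mb x=\alpha\mb m+\mb r$ with $\mb r=\sum r_i\mb 1_i$, and $\langle\cdot\rangle$ is the average over $(r_i)\in[\rho,1.5\rho]^{k+1}$. If a function of $\mb r$ has size $O(\epsilon)$, then shifting $\mb r$ by $O(\epsilon)$ changes its average by $O(\epsilon^2/\rho)$. Implied constants depend only on $L$. Define
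$$P_i(s,\mb x)=h(s,\mb x+\bd_{i0})-h(s,\mb x),\qquad D_i(s,\mb x)=h(s,\mb x)-h(s,\mb x-\mb 1_i).$$
By Lemma \ref{boxes}(1) and (4), $P_0=1$.

\smallskip
\noindent Step 1. We show that $\langle h(s,\mb x)\rangle$ is nonincreasing in $s\geq0$, and that for $d_i\geq1$
\begin{equation}\label{balance}
(d_i+1)\langle P_i\rangle\leq\langle D_i\rangle+2(d_i+1)\langle h(s-1,\mb x)-h(s,\mb x)\rangle+O(1/\rho).
\end{equation}
Take $\tau_l=R^s\theta_l$ from Lemma \ref{boxes}(3). In $\SL_2$ write $u(\theta_1)=gw_0g'$, where $w_0$ is the Weyl element and $g,g'$ are lower triangular with entries $\lesssim1$. Let $F(\mb z)$ be the entropy of $\Ad(a(s)g)\mf b(0,\mb z)$. If $z_{ij}$ is nonincreasing in $j$, then $g$ and $g'$ preserve $\mf b(0,\mb z)$ up to equivalence. For such $\mb z$ we get $F(\mb z)=F(\mb z^*)=h(s,\mb z)$, where $z^*_{ij}=z_{i,d_i-j}$. Put
$$\Phi(\mb v)=\langle F(\mb x+\mb v)+F(\mb x-\mb v)-2F(\mb x)\rangle.$$
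Then for $0<\epsilon\leq1$,
$$\Phi(\epsilon\mb w)=2\langle h(s-\epsilon,\mb x)-h(s,\mb x)\rangle,\qquad\Phi(\bd_{i0})=\langle P_i-E_i\rangle,$$
where $E_i=h(s,\mb x)-h(s,\mb x-\bd_{id_i})$.

Let $\mb v=O(\epsilon)$. Adding $O(\epsilon)\mb 1_l$ to $\mb v$ changes $\Phi(\mb v)$ by $O(\epsilon^2/\rho)$. By Lemma \ref{boxes}(2), replacing the entries of $\mb v$ by their absolute values does not increase $\Phi$. Subtract from all entries the mean of the two smallest values, take absolute values, and add this mean back. This raises the smallest value to the second smallest, and increases $\Phi$ by at most $O(\epsilon^2/\rho)$.

Start from $\epsilon\mb w+C\epsilon\mb 1_i$, with $C$ so large that the two largest values occur at $(i,0)$ and $(i,1)$. Repeating the operation, we reach $\epsilon\bd_{i0}$ plus a constant, and then a constant. Therefore
$$\Phi(\epsilon\mb w)\geq\Phi(\epsilon\bd_{i0})-O(\epsilon^2/\rho)\geq-O(\epsilon^2/\rho).$$
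Letting $\epsilon\to0$ gives the monotonicity. Taking $\epsilon=1$ gives \eqref{balance}, provided that $(d_i+1)E_i\leq D_i$.

To see this last inequality, note that the vectors $\Ad(u(\theta_l))e_{id_i}$, $0\leq l\leq d_i$, form a basis of $V_i$ with determinant $\gtrsim1$ in absolute value. Stretch $\mf b(0,\mb x)$ by the factor $R$ along one of them, and apply $\Ad(a(s))$. By Lemma \ref{boxes}(3) the entropy drops by $E_i$. Stretching along all of them lowers it by $D_i$. Now apply Lemma \ref{boxes}(2).

\smallskip
\noindent Step 2. Let $0\leq\beta\leq S$, $\mb X=\beta\mb m'+\mb x$ and $i\neq0$. We show that
\begin{equation}\label{descend}
h(S,\mb X+\mb 1_i)-h(S,\mb X)\leq(d_i+1)P_i(S-\beta,\mb x).
\end{equation}
Take the $\tau_l$ of Lemma \ref{boxes}(3) for $s=S$. The maps $\Ad(u(\tau_l))$ preserve $\mf b(S,\mb X)$ up to equivalence. By Lagrange interpolation, the intersection of the $d_i+1$ boxes $\Ad(u(\tau_l))\mf b(S,\mb X+\bd_{i0})$ is equivalent to $\mf b(S,\mb X+\mb 1_i)$. So the left side of \eqref{descend} is at most $(d_i+1)(h(S,\mb X+\bd_{i0})-h(S,\mb X))$.

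Now $\mf b(S,\mb X)=\mf b(S-\beta,\mb X-\beta\mb w)$. The entries of $\mb X-\beta\mb w-\mb x$ are $\beta j$ at $(l,j)$ for $l\neq0$, and $\beta(j-1)$ at $(0,j)$. Hence $\mb X'=\max(\mb X-\beta\mb w,\mb x)$ differs from $\mb X-\beta\mb w$ only in the direction of $u$, and it agrees with $\mb x$ at $(i,0)$. By Lemma \ref{boxes}(1) and (4), and then (2),
$$h(S,\mb X+\bd_{i0})-h(S,\mb X)=h(S-\beta,\mb X'+\bd_{i0})-h(S-\beta,\mb X')\leq P_i(S-\beta,\mb x).$$

\smallskip
\noindent Step 3. Fix $\rho$ and $S_0$, and let $o(1)$ now refer to $S\to\infty$. Let $\overline P_i$ and $\overline D_i$ be the averages over $\mb r$, $\alpha\in[0,S_0]$ and $s\in[0,S]$. Increasing $\beta$ by $2$ amounts to adding $\mb 1_i$ exactly $d_i$ times for each $i\neq0$. Averaging \eqref{descend} over $\beta\in[0,S]$ and telescoping, we get
$$\frac{2b'(S)}S\leq\sum_{i\neq0}d_i(d_i+1)\overline P_i+O(1/\rho)+o(1).$$
By \eqref{bounded}, the middle term of \eqref{balance} has average $o(1)$. Since $d_0(d_0+1)\overline P_0=6$,
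$$\frac{2b'(S)}S\leq\sum_id_i\overline D_i-6+O(1/\rho)+o(1).$$
Up to $O(1/\rho)$, the sum is the average of $h(s,\mb x+2\mb m)-h(s,\mb x)$. We telescope in $\alpha$. By monotonicity, $\langle h(s,S_0\mb m+\mb r)\rangle\leq b(S_0)+O(\rho)$ for $s\geq S_0$. Hence
$$\sum_id_i\overline D_i\leq\frac{2b(S_0)+O(\rho)}{S_0}+O(1/\rho)+o(1).$$
Let $S\to\infty$, then $S_0\to\infty$, and finally $\rho\to\infty$.
\end{proof}

\section{Calculations}
We return to the setting of section 3. Fix a moderate real number $\lambda$, and put
$$\varphi_\ell f(z)=\frac1\ell\int_0^\ell f(zu(\tau))\,e(\lambda\tau)\,d\tau.$$

\begin{proposition}\label{inverse}
Let $f$ be a function on $X$ with $|f|\leq1$ and moderate Lipschitz constant. Assume that for moderate $g\in G_1$, the points of $X_0\times\Gamma_1Ag$ where $f\neq0$ are moderate. Let $\T$ be a large subset of an interval of huge length, and let $z_t=zu(t)$. Suppose that the projection of this orbit to $X_0$ satisfies \eqref{rec} (with $a(s)=1$ if $u_0=0$). Suppose that for all $t\in\T$ the point $z_t$ is regular and $|\varphi_\ell f(z_t)|\gtrsim1$ for all moderate $\ell\geq1$. Then $\lambda\in\Sigma(z_t)$ for some $t\in\T$.
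\end{proposition}

The proof takes up this section.

\subsection{Normalization}
Regularize so that $\dim\mf h(z_t)$ is constant, and shift time so that $0$ is a density point. Let $z_0=(x,\Gamma_1g)$ with $g$ moderate. Let $\tilde u_1\in\mf a(\mathbb K_0)$ be the element with $\tilde u_1\approx\Ad(g)u_1$. It is nilpotent, and it lies in $\mf h=\Ad(g)\mf h(z_0)$. On some huge interval $[0,\ell_0]$ the curves $g\exp(tu_1)$ and $\exp(t\tilde u_1)g$ are at tiny distance. We restrict $\T$ to this interval, and replace $u_1$ by $\tilde u_1$ and $f$ by its translate by $g$. The hypotheses and the sets $\Sigma(z_t)$ are not affected. So we may assume that $g=1$ and $u_1\in\mf h(\mathbb K_0)$.

The Zariski closure of $u_1$ over $\mathbb Q_R$ consists of nilpotent matrices, and it generates $\mf h$. So $\mf h$ is the Lie algebra of a $\mathbb Q_R$-group which over the algebraic closure is generated by unipotent subgroups \cite[\S7]{Bo}, and which thus has no characters. Let $H$ be the identity component of its real points. Put $\mf k=\mf g_0\oplus\mf h$. Our orbit lies in
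$$X_H=X_0\times(\Gamma_1\cap H)\backslash H.$$
The Pl\"ucker vectors of $\mf h$ and of its ideals are fixed by $H$. So an ideal which is rational at one moderate point of $X_H$ is rational at all of them. Comparing dimensions, we get
\begin{equation}\label{minimal}
\mf h(z_t)=\mf h\quad\text{for all }t\in\T.
\end{equation}

By Chevalley's theorem, $\mf h$ is the annihilator of a moderate integral vector $\omega$ in a standard representation of $\SL_n$. Let $g_t\in\Gamma_1H$ be moderate representatives of our points. If $g_t\exp v\in\Gamma_1H$ and $|v|\leq R^{-\rho}$ with $\rho$ large and standard, then the integral vectors $g_t\omega$ and $g_t\exp(v)\omega$ coincide, so $v\in\mf h$. Therefore the points $z_t$, $t\in\T$, are covered by $R^{O(\rho)}$ balls of radius $R^{-\rho}$ in $X_H$.

Choose a maximal flag of $\mf h$-invariant subspaces of $\mathbb Q_R^n$, and a moderate basis of $\mathbb Z^n$ adapted to it. The action on the graded pieces gives a homomorphism
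$$\pi:G_0\times H\to L=G_0\times\prod_i\SL(n_i,\mathbb R)$$
and a map from $X_H$ to $Y=X_0\times\prod_i\SL(n_i,\mathbb Z)\backslash\SL(n_i,\mathbb R)$. The kernel $\mf n$ of $d\pi$ is a rational ideal of $\mf h$ consisting of nilpotent matrices. By the Jordan normal form over $\mathbb K_0$, we may conjugate $\pi$ and translate the map to $Y$ by a moderate element, so that $\bar u=d\pi(u)$ is standard. Both $d\pi$ and its inverse on $\mf k/\mf n$ have moderate norm. Let $y_t$ be the image of $z_t$.

\begin{lemma}
After regularizing, the orbit $y_t$ satisfies \eqref{rec}.
\end{lemma}
\begin{proof}
Fix $s$ and a factor $\SL(n_i,\mathbb R)$. Suppose that a nonzero primitive subgroup $\Delta$ has covolume less than $1$ in the lattice $y_ta(s)$ for all $t\in[0,\ell_0]$. Then it is proper, and its covolume in $y_t$ is moderate on a huge interval. By Markov's inequality, $u_1$ preserves the span of $\Delta$ mod $\mf o$. This span is defined over $\mathbb Q_R$, so $\mf h$ preserves it by \eqref{minimal}. This contradicts the maximality of the flag. Hence Theorem \ref{KM} applies, and outside a thin set of times $y_ta(s)$ has no nonzero vector shorter than $R^{-1}$.
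\end{proof}

If $\mf m\subset\mf n$ is a rational ideal of $\mf h$, then $M=\exp\mf m$ has compact orbits in $X_H$. We give them their invariant probability measures. The orbits through moderate points have moderate diameter. Consider all pairs consisting of such an ideal and a subset of $\T$, large in some huge interval, on which
\begin{equation}\label{resonant}
\|\varphi_\ell f\|_{L^2(z_tM)}\gtrsim1\quad\text{for all moderate }\ell\geq1.
\end{equation}
The pair $(0,\T)$ is one of them. We fix a pair with $\dim\mf m$ maximal, and call the subset $\T$ again. From now on $C$ denotes standard constants which may depend on these data, but not on the parameters $B,\sigma,\rho',S$ below.

\subsection{The drift}
In this subsection vectors of $\mf k$ are measured in $\mf k/\mf m$ unless we say otherwise. We write $v(\tau)=\Ad(u(-\tau))v$. For an integer $B$ consider the following two statements.

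\begin{enumerate}
\item[(I$_B$)] There are a unit vector $c\in\mf n/\mf m$ with $|[u,c]|\leq R^{-B}$, an interval $J'$ with $|J'|\geq R^B$, and $\T'\subset\T\cap J'$ with $|\T'|\geq R^{-1/B}|J'|$, such that the following holds for all $t\in\T'$ and $a=1,\dots,B$. The set of $\delta\in[-R^a,R^a]$ for which $z_t\exp(\delta c)M$ is within $R^{-B}$ of $\bigcup_{t'\in\T}z_{t'}M$ has measure at least $R^{a-1/B}$.
\item[(II$_B$)] There are a moderate $\ell\geq R^B$, at least $R^B$ times $t_0,t_1,\ldots\in\T$, vectors $v_i\in\mf k$ with $z_{t_i}=z_{t_0}\exp v_i$, and polynomials $q_i(\tau)=\alpha_i\tau^2+\beta_i\tau$, such that $|\alpha_i-\alpha_j|\geq R^B\ell^{-2}$ for $i\neq j$ and
$$|v_i(\tau)-q_i(\tau)u|\leq R^{-B},\qquad q_i(\tau)^2\leq R^{-B}\ell\qquad(|\tau|\leq\ell).$$
\end{enumerate}

\begin{lemma}\label{nodrift}
Statement {\rm(I$_B$)} fails for all large standard $B$.
\end{lemma}
\begin{proof}
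Otherwise it holds for some infinite $B$. Then $\T'$ is large in a huge interval and $[u,c]\approx0$. For $t\in\T'$ let $\mf m_t\subset\mf n$ be the smallest subalgebra which is rational at $z_t$ and contains $\mf m$ and $c$ mod $\mf o$. Regularize so that its dimension is constant and its Pl\"ucker vector $\omega_t$ has norm at most $R^{B_0}$, with $B_0$ standard.

Let $t$ be a density point. For moderate $\tau$, the map $\Ad(u(-\tau))$ preserves $\mf m+\mathbb Kc$ and carries the rational structure at $z_t$ to that at $z_{t+\tau}$. So $\omega_{t+\tau}=\pm u(-\tau)\omega_t$ when $t+\tau\in\T'$. Thus the polynomial $u(-\tau)\omega_t$ is bounded by $R^{B_0}$ on a large subset of $[0,R^a]$, for every standard $a$. By the Remez inequality its derivative at $0$ is tiny, so $u_1$ normalizes $\mf m_t$ mod $\mf o$. By \eqref{minimal}, $\mf m'=\mf m_t$ is an ideal of $\mf h$. It is then rational at all our points, and by dimension $\mf m_t=\mf m'$ for all $t\in\T'$.

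Let $t\in\T'$. By the minimality of $\mf m_t$, no nontrivial moderate horizontal character of the nilmanifold $z_tM'/M$ is tiny on $c$. The function $\Psi(z)=\|\varphi_\ell f\|^2_{L^2(zM)}$ has a moderate Lipschitz constant when $\ell$ is moderate. By Theorem \ref{GT}, for large standard $a$ its average over $\{z_t\exp(\delta c):|\delta|\leq R^a\}$ is within $R^{-1}$ of $\|\varphi_\ell f\|^2_{L^2(z_tM')}$. By (I$_B$) and \eqref{resonant}, this average is $\gtrsim1$. So $(\mf m',\T')$ satisfies \eqref{resonant}, contrary to the maximality of $\mf m$.
\end{proof}

\begin{lemma}\label{drift}
If $\bar u\neq0$, then for each standard $B$ either {\rm(I$_B$)} or {\rm(II$_B$)} holds.
\end{lemma}
\begin{proof}
Fix a large standard $\rho$, independent of $B$. Choose standard integers $B_1,B_2,\sigma,\rho',S$ in this order, each sufficiently large in terms of $B$ and the preceding ones, with $S$ a multiple of $\sigma$. The symbol $\varepsilon$ stands for a quantity $R^{C\sigma-\rho'}$.

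\smallskip
\noindent Step 1: the choice of a scale. Let $\mf b_s$ be the set of $v\in\mf k$ which have norm at most $R^{-\rho}$ in $\mf k$ and satisfy $|v(\tau)|\leq R^{-\rho}$ in $\mf k/\mf m$ for $|\tau|\leq R^s$. This is a box in $X_H$, and $\vol\mf b_s\ll R^{Ca}\vol\mf b_{s+a}$. Let $\mc B_s$ be its partition. Let $\mc K$ be the partition attached to the box
$$\mf b(S,S\mb m'+\rho'\mb 1)\cap\mf b(0,\rho'\mb 1)$$
in $Y$. Let $\mc C$ be the partition attached to the ball of radius $R^{-\rho'}$ in $\mf k$. For rational $l\geq0$, let $\mc I_l$ be the partition of time into dyadic intervals of length between $R^l/2$ and $R^l$.

Regularize as in section 4, and arrange also that $|\mc C(t)\cap\mc I_l(t)|=R^{l-\iota(l)+o(1)}$ on $\T_1$. The argument of Lemma \ref{part} shows that $\iota$ is nondecreasing with values in $[0,C\rho']$.

By Lemma \ref{boxes}, $H(\mc K)\leq b'(S)+S+C\rho'$. By \eqref{count} and Lemma \ref{part}(1), $H(\mc B_S)\geq b(S)-C$. Also $H(\mc B_0)\leq C$. So Proposition \ref{entropy} gives
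$$H(\mc B_S\vee\mc K)-H(\mc B_0\vee\mc K)\geq1.9S.$$
Each increment $H(\mc B_{s+\sigma}\vee\mc K)-H(\mc B_s\vee\mc K)$ is at most $C\sigma$. Hence it is at least $1.5\sigma$ for a proportion $1/C$ of the multiples $s$ of $\sigma$ in $[0,S)$. Since $S$ is large, one of these satisfies
\begin{equation}\label{stable}
s\geq2\rho',\qquad\iota(s+\sigma)-\iota(s-\rho')\leq\eta:=1/(4B).
\end{equation}
Put $\ell=R^{s+\sigma}$. By Lemma \ref{part}(1), some atom of $\mc B_s\vee\mc K$ contains a set $\mc S$ of at least $R^{1.4\sigma}$ density points of $\T_1$ lying in distinct atoms of $\mc B_{s+\sigma}$.

\smallskip
\noindent Step 2: displacements. For $t,t'\in\mc S$ write $z_{t'}=z_t\exp v$ with $v\in7\mf b_s$, and let $|\tau|\leq\ell$. Then $|v(\tau)|\leq R^{C\sigma}$, and $|[u,v(\tau)]|=|v'(\tau)|\leq\varepsilon$. Write $d\pi(v)=\sum v_{ij}e_{ij}$. Since $v\in7\mf b_s$, we have $|v_{0j}|\ll R^{-sj}$. Since $t,t'$ share an atom of $\mc K$, we have $|v_{00}|\ll R^{-\rho'}$, and $|v_{ij}|\ll R^{-\rho'-Sj}$ for $i\neq0$. So $d\pi(v(\tau))=q(\tau)\bar u+O(\varepsilon)$, where
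$$q(\tau)=q_{tt'}(\tau)=\tfrac12v_{02}\tau^2-v_{01}\tau=O(R^{2\sigma}).$$
Let $\nu(\tau)=\nu_{tt'}(\tau)$ be the orthogonal projection of $v(\tau)-q(\tau)u$ to $\mf n/\mf m$. It is a polynomial. We have $v(\tau)=q(\tau)u+\nu(\tau)+O(\varepsilon)$, and both $\nu(0)$ and $[u,\nu(\tau)]$ are $O(\varepsilon)$. By \eqref{path}, $\exp v(\tau)=\exp(\nu(\tau))\,u(q(\tau))\,O(\varepsilon)$ modulo $M$. Therefore
\begin{equation}\label{shadow}
z_{t'+\tau-q(\tau)}\in z_{t+\tau}\exp(\nu(\tau))\,O(\varepsilon)\,M.
\end{equation}
Composing the displacements of three points, first in $L$ and then modulo $M$, gives
\begin{equation}\label{cocycle}
q_{tt''}=q_{tt'}+q_{t't''}+O(\varepsilon),\qquad\exp\nu_{tt''}=\exp(\nu_{tt'})\exp(\nu_{t't''})\,O(\varepsilon).
\end{equation}
Call $t,t'$ \emph{neighbours} if $\sup_{|\tau|\leq\ell}|\nu_{tt'}(\tau)|\leq R^{B_2}$. This relation is symmetric. Either some point has at least $R^{1.4\sigma-2}$ neighbours, or there are at least $R$ points no two of which are neighbours.

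\smallskip
\noindent Step 3: a point $t_*$ has $R^{1.4\sigma-2}$ neighbours. Sort its neighbours $t$ by the polynomial $\nu_{t_*t}$, up to a uniform error $R^{-CB_2}$, and by the linear coefficient of $q_{t_*t}$, up to an error $1/\ell$. There are at most $R^{\sigma+CB_2}$ classes, so some class has $R^{0.3\sigma}$ elements. For $t,t'$ in this class, \eqref{cocycle} gives $|\nu_{tt'}|\leq R^{-B-1}$, and the linear coefficient of $q_{tt'}$ is $O(1/\ell)$.

If the leading coefficient of $q_{tt'}$ is at most $2R^B\ell^{-2}$ in absolute value, then $|v(\tau)|\leq R^{B+C}$ for $|\tau|\leq\ell$. Markov's inequality then gives $v\in O(1)\mf b_{s+\sigma-B-C}$. By \eqref{count}, for given $t$ this happens for at most $R^{CB}$ points $t'$. So we can select more than $R^B$ points between which it never happens. By \eqref{cocycle} they satisfy (II$_B$).

\smallskip
\noindent Step 4: there are $R$ pairwise non-neighbours. Let $t_*$ be one of them. For each of these points $t$, the set of $\tau\in[0,\ell/2]$ with $t+\tau-q_{t_*t}(\tau)\in\T_1$ is large. By the Cauchy--Schwarz inequality two of these sets, say those of $t$ and $t'$, have large intersection. Take $\tau-q_{t_*t}(\tau)$ as a new variable, and use \eqref{shadow} and \eqref{cocycle}. We obtain a large set $\Theta\subset[0,\ell]$ and a map $\tau\mapsto\hat\tau$ with derivative $1+o(1)$ such that for $\tau\in\Theta$
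\begin{equation}\label{pair}
t+\tau\in\T_1,\qquad\hat\tau\in\T,\qquad z_{\hat\tau}\in z_{t+\tau}\,g(\tau)\,O(\varepsilon)\,M,\quad\text{where }g=\exp\nu_{tt'}.
\end{equation}

The velocity $w=g^{-1}g'$ is a polynomial of bounded degree with values in $\mf n/\mf m$. Let $W$ be its supremum on $[0,\ell]$. Since $\nu(0)$ is small and $t,t'$ are not neighbours, $R^{B_2/C}\leq\ell W\leq R^{C\sigma}$. By the Remez inequality we may assume that $|w|\geq W/R$ on $\Theta$. Replace $\Theta$ by its intersection with an interval $I$ of length $\ell R^{-B_1}$ in which it is large. Let $w_0$ be a value of $w$ on $\Theta$, and put $c=w_0/|w_0|$. Then $|[u,c]|\leq\varepsilon$, and $|w-w_0|\ll R^{1-B_1}|w_0|$ on $I$. As in \eqref{path},
$$g(\tau')=g(\tau)\exp(\delta c)\,O(R^{CB-B_1}),\qquad\delta=|w_0|(\tau'-\tau),$$
for $\tau,\tau'\in I$ with $|\delta|\leq R^B$. Suppose also that $\tau,\tau'\in\Theta$ and that $t+\tau$ and $t+\tau'$ lie in one atom of $\mc C$. Then \eqref{pair} gives
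\begin{equation}\label{return}
z_{\hat\tau}\exp(\delta c)\in z_{\hat\tau'}\,O(R^{-B-1})\,M.
\end{equation}

It remains to count these $\delta$. Let $l'=s-\rho'$. For $a\in\{1,\dots,B\}$ choose a rational $l$ with $R^{a-\eta}\leq R^l|w_0|\leq R^a$. Then $l'\leq l\leq s+\sigma$ and $R^l\leq|I|$. Inside $\T_1$, an interval of $\mc I_l$ meets $\lesssim R^{\iota(l)}$ atoms of $\mc C$. So for all $\tau\in\Theta$ outside a set which is thin in $I$, the set
$$(t+\Theta)\cap\mc C(t+\tau)\cap\mc I_l(t+\tau)$$
has measure at least $R^{l-\iota(l)-\eta}$. Each interval of $\mc I_{l'}$ contains a part of it of measure $\lesssim R^{l'-\iota(l')}$. By \eqref{stable}, it meets $\gtrsim R^{l-l'-2\eta}$ such intervals. Moving $\tau'$ inside one of them changes $\delta$ by at most $\varepsilon$. So \eqref{return} holds, with a suitable $\hat\tau'\in\T$, for a set of $\delta\in[-R^a,R^a]$ of measure $\gtrsim R^{a-3\eta}$. Discard the $B$ thin sets, and let $\T'$ consist of the remaining times $\hat\tau$. This gives (I$_B$).
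\end{proof}

\subsection{Fourier analysis on the fibres}
Let $\mf r\subset\mf n$ be a rational ideal of $\mf h$. A \emph{character} of $\mf r$ at $z\in X_H$ is a linear form which vanishes on $[\mf r,\mf r]$ and is integral on $\{v\in\mf r:z\exp v=z\}$. At a moderate point there are moderately many characters of norm below a given moderate bound, and they are rational. A character $\chi$ is \emph{invariant} if it vanishes on $[\mf h,\mf r]$. It is then a character at every point, and we put
$$f^\chi(z)=\int_{z\exp\mf r}f(z\exp v)\,e(-\chi(v))\,dv.$$
This function has a moderate Lipschitz constant independent of $\chi$, and $f^\chi(z\exp v)=e(\chi(v))f^\chi(z)$ for $v\in\mf r$.

\begin{lemma}\label{fibre}
There is a standard $C_1$ such that for every $t\in\T$ and every moderate $\ell\geq R^{C_1}$, some invariant character $\chi$ of $\mf m$ satisfies $|\chi|\leq R^{C_1}$ and $|\varphi_\ell f^\chi(z_t)|\geq R^{-C_1}$.
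\end{lemma}
\begin{proof}
By \eqref{resonant} and saturation, it suffices to prove the following. If $z=z_t$ with $t\in\T$, $\ell$ is huge and $\|\varphi_\ell f\|_{L^2(zM)}$ is not tiny, then $\varphi_\ell f^\chi(z)$ is not tiny for some moderate invariant character $\chi$ of $\mf m$.

Choose a rational ideal $\mf m_0\subset\mf m$ of maximal dimension with a moderate invariant character $\chi$ such that $\|\varphi_\ell f^\chi\|_{L^2(zM)}$ is not tiny. If $\mf m_0=\mf m$ we are done, since $|\varphi_\ell f^\chi|$ is then constant on $zM$. Otherwise let $\mf z/\mf m_0\neq0$ be the centre of $\mf m/\mf m_0$, and let $\mf r=\{v\in\mf z:\chi([v,\mf z])=0\}$. Both are rational ideals of $\mf h$.

\smallskip
\noindent Case 1: $\mf r\neq\mf m_0$. On each orbit $z'\exp\mf r$ the function $f^\chi$ factors through a torus. Let $\hat f(z',\xi)$ be its Fourier coefficients, indexed by the characters $\xi$ of $\mf r$ at $z'$. The coefficients of $\varphi_\ell f^\chi$ are
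$$\frac1\ell\int_0^\ell\hat f(z'u(\tau),\xi_\tau)\,e(\lambda\tau)\,d\tau,\qquad\xi_\tau=\xi\circ\Ad(u(\tau)).$$
By the Lipschitz bound, discarding the terms with $|\xi_\tau|>R^{B}$ changes this sequence by at most $R^{C-B}$ in $\ell^2$ norm. We take $B$ large and standard. The truncated sequence has moderate $\ell^1$ norm, because $f^\chi$ is supported at moderate points. Hence for $z'=zm$, with $m$ in a set of non-tiny measure in a moderate ball of $M$, some truncated coefficient is not tiny.

For such a coefficient, $|\xi_\tau|\leq R^B$ on a non-tiny proportion of $[0,\ell]$. By the Remez and Markov inequalities, $\xi$ is moderate and $\xi\circ\ad u$ is tiny. Write $\xi=\xi^0\circ\Ad(m)$, where $\xi^0$ is a moderate character at $z$. The same $\xi^0$ occurs for a set of $m$ of non-tiny measure. The Remez inequality, applied to the polynomial $\xi^0\circ\Ad(m)\circ\ad u$ in $\log m$, shows that $\xi^0\circ\ad u$ is tiny. By \eqref{minimal}, $\xi^0$ is invariant. So the coefficient is $\varphi_\ell f^{\xi^0}(zm)$, and the pair $(\mf r,\xi^0)$ contradicts the maximality of $\mf m_0$.

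\smallskip
\noindent Case 2: $\mf r=\mf m_0$. Then $\mf z/\ker\chi$ is a Heisenberg algebra. It acts on the $\chi$-equivariant functions in $L^2(z'M)$, for any $z'\in X_H$. Let $v$ be a unit vector in it, and let $\Pi$ be the spectral projection of the derivative $\partial_v$ to frequencies in $[-\eta,\eta]$, with $\eta$ tiny. We claim that $\|\Pi f^\chi\|$ is tiny.

If $v$ is at tiny distance from the centre, then $\partial_vf^\chi$ is, up to a tiny error, a non-tiny multiple of $f^\chi$, and the claim is clear. Otherwise there is a moderate $v'$ with $\chi([v,v'])=1$. Translation by $\exp(3j\eta v')$ shifts the spectrum of $\partial_v$ by $3j\eta$, and it moves $f^\chi$ by a tiny amount if $j\leq\eta^{-1/2}$. So $f^\chi$ has a huge number of orthogonal components of norm $\approx\|\Pi f^\chi\|$, which proves the claim.

The algebra $\mf h$ acts nontrivially on $\mf z/\ker\chi$, so by \eqref{minimal} there is a unit vector $w$ in it with $[u,w]\not\approx0$. By the Remez inequality, $|\Ad(u(\tau))w|\geq\ell^{1/2}$ for all but a tiny proportion of $\tau\in[-\ell,\ell]$. For such $\tau$ let $v$ be the unit vector in the direction of $\Ad(u(\tau))w$. Then $\partial_v(f^\chi(\,\cdot\,u(\tau)))$ is tiny. By the claim, the inner product of $f^\chi$ and $f^\chi(\,\cdot\,u(\tau))$ on every $M$-orbit is tiny. Expanding the square, we find that $\|\varphi_\ell f^\chi\|_{L^2(zM)}$ is tiny, a contradiction.
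\end{proof}

\begin{proof}[Proof of Proposition \ref{inverse}]
Suppose first that $\bar u=0$, so that $u\in\mf n$. Then $u\in\mf m$, since otherwise (I$_B$) would hold for all standard $B$, with $c$ a multiple of $u$ and $\T'$ a set of density points. So $f^\chi(zu(\tau))=e(\tau\chi(u))f^\chi(z)$. Lemma \ref{fibre} gives $\min|\lambda+\chi(u)|\leq R^{C_1}/\ell$ for all large moderate $\ell$, the minimum being over the invariant characters with $|\chi|\leq R^{C_1}$. Hence $\lambda\in\Sigma(z_t)$.

Now let $\bar u\neq0$. By Lemmas \ref{nodrift} and \ref{drift}, (II$_B$) holds for all large standard $B$. Comparing the coefficients of $\tau^2$ shows that $u$ is within $O(R^{-B})$ of $\ad(u)^2\mf k+\mf m$. As $u_1$, $\mf h$ and $\mf m$ are defined over $\mathbb K_0$, and $u_0\in\ad(u_0)^2\mf g_0$, we get
$$u=u^\flat+\zeta,\qquad u^\flat\in\ad(u)^2\mf k,\quad\zeta\in\mf m(\mathbb K_0).$$
We compute modulo $[\mf h,\mf m]$. By Lemma \ref{algebra}(2) over $\mathbb K_0$, the central subspace $\mf m$ has a complement containing the image of $\ad u$, with moderate projections. Write $v=v^\flat+v^\sharp$ accordingly, with $v^\sharp\in\mf m$.

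Take the data of (II$_B$). The polynomial $E(\tau)=v_i^\flat(\tau)-q_i(\tau)u^\flat$ is $O(R^{C-B})$ for $|\tau|\leq2\ell$. For $0\leq\tau\leq\ell$, $0\leq s\leq1$ and $\tau_s=\tau-sq_i(\tau)$,
$$\Ad(u(sq_i(\tau)))E(\tau)=E(\tau_s)+(q_i(\tau_s)-q_i(\tau))u^\flat=O(R^{C-B}).$$
By \eqref{path}, $\exp(v_i(\tau))\,u(-q_i(\tau))=\exp(v_i^\sharp-q_i(\tau)\zeta)\,O(R^{C-B})$. So for each invariant character $\chi$,
$$f^\chi(z_{t_i+\tau-q_i(\tau)})=e(\chi(v_i^\sharp)-\chi(\zeta)q_i(\tau))\,f^\chi(z_{t_0+\tau})+O(R^{C-B}).$$
Put $\mu=\lambda+\chi(\zeta)$. A change of variable gives
$$|\varphi_\ell f^\chi(z_{t_i})|=\left|\frac1\ell\int_0^\ell f^\chi(z_{t_0+\tau})\,e(\lambda\tau)\,e(-\mu q_i(\tau))\,d\tau\right|+O(R^{C-B}).$$
By Lemma \ref{fibre}, there is one $\chi$ with $|\chi|\leq R^{C_1}$ for which the left side is at least $R^{-C_1}$ for at least $R^{B-C}$ indices $i$.

If $|\mu|\geq R^{-B/2}$, then by van der Corput's lemma the functions $e(\mu q_i)$ have pairwise normalized inner products $O(R^{-B/4})$ on $[0,\ell]$. For large $B$, a function bounded by $1$ can then have correlation $\frac12R^{-C_1}$ with only $O(R^{2C_1})$ of them. This is a contradiction. So $\min_{|\chi|\leq R^{C_1}}|\lambda+\chi(\zeta)|\leq R^{-B/2}$ for all large standard $B$, and $\lambda\in\Sigma(z_t)$ for $t\in\T$.
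\end{proof}

\section{Proof of the Main Theorem}
\begin{proof}[Proof of Theorem \ref{osc}]
We may pass to a finite cover. So we assume that the factor of kind (a) is the group of real points of a simply connected group, and that its lattice is a product of irreducible ones. By Margulis' arithmeticity theorem \cite{Ma}, the non-uniform irreducible factors of higher rank are of kind (b). Thus $\Gamma\backslash G$ is the product of a compact quotient of a semisimple group, a quotient of a group $\mb G_a(\mathbb R)$ by a finite index subgroup of $\mb G_a(\mathbb Z)$, and non-compact quotients $\Gamma^{(j)}\backslash G^{(j)}$ of real rank one. A semisimple Lie algebra has finitely many nilpotent conjugacy classes. So after conjugating, the components of $u$ outside $\mb G_a$ belong to a finite list.

Suppose that the theorem fails for $\delta=1/k$ for every $k$, with data $u_k,f_k,\vartheta_k$. Choose a violating $T_k$ so large that $T_k^{1/k}$ exceeds $k$, $|u_k|$, $1/\vartheta_k$, $1/(1-\vartheta_k)$, the Lipschitz norm of $f_k$, and the size of representatives for the support of $f_k$. Put $R_k=T_k^{1/\sqrt k}$ and pass to the ultraproduct. Then $T$ is huge, and $\xi^{\pm1}$ are moderate. Let $z_t=pu(t)$ and $\psi(t)=\xi T^{1-\vartheta}t^\vartheta$. After multiplying $f$ by a constant, we have $|f|\leq1$ and
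$$\int_JF(t)\,dt=\kappa T,\qquad F(t)=\operatorname{Re}\big(f(z_t)e(\psi(t))\big),\qquad\kappa\gtrsim1.$$

Let $J=[t_-,t_+]$ and $F_1(t)=\int_{t_-}^t(F-\kappa/2)$. The function $F_2(t)=\min_{[t,t_+]}F_1$ is nondecreasing with slope at most $1$, and it increases by at least $\kappa T/2$. It is locally constant where $F_2<F_1$. So $\{F_1=F_2\}$ has measure at least $\kappa T/2$. Let $\T$ be this set with the points within $\kappa T/4$ of $t_+$ removed. It is large in $[T,2T]$, and $\int_t^{t+\ell}F\geq\kappa\ell/2$ for $t\in\T$ and $0<\ell\leq\kappa T/4$. In particular $z_t$ lies in the support of $f$. Since $\psi''$ is tiny,
\begin{equation}\label{pliss}
\left|\frac1\ell\int_0^\ell f(z_tu(\tau))\,e(\psi'(t)\tau)\,d\tau\right|\gtrsim1\quad\text{for }t\in\T\text{ and moderate }\ell\geq1.
\end{equation}

Consider a rank one factor, in which the orbit is $\Gamma^{(j)}gu(t)$. Call it \emph{cuspidal} if $(gu(t))^{-1}\omega_N$ is moderate on all of $[T,2T]$ for some $N$ as in Theorem \ref{GR}.

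Suppose the factor is not cuspidal, and let $s$ be standard. The intervals of $[T,2T]$ on which some $|(gu(t)a(s))^{-1}\omega_N|$ is less than $\epsilon_0$ are disjoint, and none is all of $[T,2T]$. By the Remez inequality, the set where one of these norms is less than $R^{-1}$ is thin. So after regularizing, this factor satisfies \eqref{rec}.

Suppose the factor is cuspidal. Changing $g$ by an element of $\Gamma^{(j)}$, we may take $N=N_j$ to be standard. For $t\in\T$ the vector $(gu(t))^{-1}\omega_N$ is neither huge nor tiny. By the Iwasawa decomposition, $gu(t)\in(\Gamma^{(j)}\cap N)g_t$ with $g_t$ moderate. By Markov's inequality, $\Ad(g_t)u$ annihilates $\omega_N$ mod $\mf o$. In real rank one, a nilpotent element normalizing $\mf n$ lies in $\mf n$, and this remains true over the real closed field $\mathbb K$. So $\Ad(g_t)u\in\mf n$ mod $\mf o$. By Mal'cev's theorem \cite[Chapter II]{Ra}, $N_j$ is the group of real points of a unipotent $\mathbb Q$-group, in which $\Gamma^{(j)}\cap N_j$ has finite index in the integer points.

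Let $G_0$ be the product of the factor with compact quotient and the non-cuspidal factors. Let $G_1$ be the product of the other factors. Let $A=\mb G_a(\mathbb R)\times\prod N_j$, over the cuspidal $j$, and let $\Gamma_1=\Gamma\cap A$. Lift the orbit and $f$ to the space $X$ of section 3. The points $z_t$, $t\in\T$, are regular. The function $f$ satisfies the support condition of Proposition \ref{inverse}, because the quotients of the $N_j$ are compact.

After regularizing, the relation $\psi'(t)\in\Sigma(z_t)$ holds for all $t\in\T$ or for none. The first possibility contradicts Proposition \ref{linear}. For the second, take an interval of length $\sqrt T$ in which $\T$ is large. On it $\psi'$ is constant mod $\mf o$, so \eqref{pliss} contradicts Proposition \ref{inverse}.
\end{proof}

From here on all objects are ordinary.

\begin{proof}[Proof of the main theorem]
Since $\mu_p$ is a probability measure, we may assume that $f$ is Lipschitz with compact support. Let $\delta<1$ be as in Theorem \ref{osc} and let $0<\gamma<\gamma_0=\delta/4$. Put $\vartheta=1/(1+\gamma)$ and $\phi(x)=f(pu(x^{1+\gamma}))$. Let $N_1<N_2$ be integers with $N_2^{1+\gamma}\leq2T$, where $T=N_1^{1+\gamma}$. On $[N_1,N_2]$ the function $\phi$ has Lipschitz constant $O(N_1^\gamma)$. Integrating against the Fej\'er kernel of order $Q=\lfloor N_1^{\delta/2}\rfloor$, we get
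$$\sum_{N_1\leq n<N_2}\phi(n)=\sum_{|k|<Q}\Big(1-\frac{|k|}Q\Big)\int_{N_1}^{N_2}\phi(x)e(kx)\,dx+O\Big(1+\frac{N_1^{1+\gamma}\log Q}Q\Big).$$
For $k\neq0$ substitute $t=x^{1+\gamma}$. The phase becomes $\xi T^{1-\vartheta}t^\vartheta$ with $\xi=kN_1^{-\gamma}$, and $T^{-\delta}\leq|\xi|\leq T^\delta$. By Theorem \ref{osc} and integration by parts, each of these integrals is $O(N_1T^{-\delta})$. So the sum differs from $\int_{N_1}^{N_2}\phi$ by $O(N_1^{1-\delta/5})$. Adding over geometrically growing ranges gives
$$\frac1N\sum_{n=0}^{N-1}\phi(n)=\frac1N\int_0^{N^{1+\gamma}}f(pu(t))\,\vartheta t^{\vartheta-1}\,dt+O(N^{-\delta/5}),$$
which is Remark \ref{rate}. By \eqref{ratner} and integration by parts, the right side tends to $\int f\,d\mu_p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $f(pu(\lfloor t\rfloor))=\tilde f(pu(t),t\bmod1)$, where $\tilde f(x,\theta)=f(xu(-\theta))$ for $0\leq\theta<1$. This function on $\Gamma\backslash G\times\mathbb R/\mathbb Z$ is bounded, and it is continuous off $\{\theta=0\}$. That set is null for the limit measure of the orbit of $(p,0)$. By the main theorem, the averages of $\tilde f$ along the times $n^{1+\gamma}$ converge to $\lim\frac1N\int_0^Nf(pu(\lfloor t\rfloor))\,dt=\lim\frac1N\sum_{n<N}f(pu(n))$.
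\end{proof}

\section{Further Discussions}
The condition $\vartheta<1$ was used only in Proposition \ref{linear}. If $G$ is semisimple and $\Gamma$ is cocompact, we can take $G_1$ trivial. Then $\Sigma(z)=\{0\}$, and Proposition \ref{inverse} alone gives the contradiction. So the proof also yields a bound for linear phases.

\begin{theorem}
Let $\Gamma$ be a cocompact lattice in a connected semisimple linear Lie group $G$. There is $\delta>0$ such that for every unipotent $\{u(t)\}$ and every Lipschitz $f$,
$$\left|\int_0^Tf(pu(t))\,e(\lambda t)\,dt\right|\ll_{u,f}T^{1-\delta}$$
uniformly for $p\in\Gamma\backslash G$, $T\geq1$ and $T^{-\delta}\leq|\lambda|\leq T^\delta$.
\end{theorem}

Two questions remain. Our argument needs orbit pieces which return close to each other for much longer than the gap $n^\gamma$. It therefore says nothing about large $\gamma$, and in particular nothing about the squares. Also, we have not treated non-arithmetic lattices in groups with a nontrivial radical, or non-uniform non-arithmetic lattices in groups with compact factors. Section 4 applies to their semisimple quotients, but the rational structure of section 3 would need a substitute.

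\end{document}
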